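\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\P{\mathbf P}
\def\K{\mathcal K}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\A{\mathsf A}
\def\one{\mathbf 1}
\def\ov{\overline}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\eps{\epsilon}
\def\la{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Gibbs dynamics below the half-wave dispersion]{Gibbs measure dynamics for the fractional NLS below the half-wave dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

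\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on the circle with dispersion $|D_x|^\alpha$ and data distributed according to the Gibbs measure. Strong solutions were known only for $\alpha>1$. We construct them for $\frac78<\alpha<1$, where the data are distributions and the equation has to be renormalized. The whole sequence of Galerkin approximations converges almost surely, globally in time and at a polynomial rate. The limit preserves the Gibbs measure and satisfies the group law almost surely. The proof rests on an estimate for the linearized flow around stationary solutions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
When the truncations of a Hamiltonian PDE have invariant Gibbs measures, compactness often produces stationary weak solutions. It does not show that these solutions are determined by their initial data, so it gives no dynamical system and no recurrence. Since Bourgain's work \cite{B}, that further step has usually been taken through a local Cauchy theory. The fractional NLS is a good test of how much dispersion the step requires. We show that it can be taken for a dispersion weaker than that of the half-wave equation.

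\subsection{The equation and its Gibbs measure}
Let $\T$ carry its normalized measure, and consider
\begin{equation}\label{FNLS}
i\partial_tu+|D_x|^\alpha u+|u|^2u=0,\qquad (t,x)\in\R\times\T .
\end{equation}
Put $\sigma_n=(1+|n|^\alpha)^{-1}$. Let $\mu$ be the law of $\sum_n\sigma_n^{1/2}g_ne^{inx}$, where the $g_n$ are independent standard complex Gaussians. It is carried by $H^r(\T)$ for $r<\frac{\alpha-1}2$. Let $\Pi_N$ be the projector on $|n|\le N$. For $\alpha\le1$ the constants $c_N=\sum_{|n|\le N}\sigma_n$ diverge, and one uses the Wick ordered quantities
\begin{align*}
f_N(u)&=\frac12\int_\T\big(|\Pi_Nu|^4-4c_N|\Pi_Nu|^2+2c_N^2\big),\\
\cN_N(u)&=\Pi_N\big((|\Pi_Nu|^2-2c_N)\Pi_Nu\big).
\end{align*}
For $\frac78<\alpha\le1$, the sequence $f_N$ has a limit $f$ in $L^p(\mu)$, and $d\rho=Z^{-1}e^{-f}d\mu$ is a probability measure equivalent to $\mu$ \cite[Proposition 1.1]{ST1}. This is the Gibbs measure. Also, $\cN_N$ has a limit $\cN$ in $L^2(\mu;H^{-1})$. The Galerkin approximations are the global solutions of
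\begin{equation}\label{Gal}
i\partial_tu_N+|D_x|^\alpha u_N+\cN_N(u_N)=0,\qquad u_N(0)=\Pi_N\phi .
\end{equation}
They differ from the Galerkin approximations of \eqref{FNLS} by the factor $e^{-2ic_Nt}$.

\subsection{Earlier results}
For $\alpha>1$ no renormalization is needed. The Gibbs flow was constructed by Demirbas \cite{Dem} for $\alpha>\frac43$. Sun and Tzvetkov obtained it for $\alpha>\frac65$ in \cite{ST1}, and for $\alpha>\frac{31-\sqrt{233}}{14}$ in \cite{ST2}. Liang and Wang \cite{LW} reached all $\alpha>1$. They also showed that the second Picard iterate is no longer smoothing at $\alpha=1$, and they expected the range $\alpha>1$ to be optimal. See \cite{WYZZ} for recent work on $\T^2$.

For $\alpha\le1$, to our knowledge, only weak solutions are available. They are due to Burq, Thomann and Tzvetkov \cite{BTT} for $\alpha=1$, and to Sun and Tzvetkov \cite[Theorem 2]{ST1} for $\frac78<\alpha\le1$. They are obtained along a subsequence, after a change of probability space. It was conjectured in \cite[Remark 5.2]{ST1} that strong solutions exist for some $\alpha\le1$ after renormalization.

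\subsection{Strong solutions for $\alpha<1$}
Our result covers every $\alpha<1$ for which the measure is constructed in \cite{ST1}.

\begin{theorem}\label{main}
Let $\frac78<\alpha<1$ and $r<\frac{\alpha-1}2$. There is $\kappa>0$ with the following property. For $\mu$-almost every $\phi$ there is $u=\Phi(\cdot)\phi\in C(\R;H^r(\T))$ such that the solutions of \eqref{Gal} satisfy
\[
\sup_{|t|\le T}\|u_N(t)-u(t)\|_{H^r}\le C(\phi,T)N^{-\kappa}\qquad\text{for all }T>0,\ N\in\mathbb N .
\]
Almost surely, $u$ solves $i\partial_tu+|D_x|^\alpha u+\cN(u)=0$, $u(0)=\phi$, in the sense of distributions. Each map $\Phi(t)$ preserves $\rho$. For all $t,t'\in\R$, we have $\Phi(t+t')=\Phi(t)\circ\Phi(t')$ almost surely.
\end{theorem}

The Poincar\'e recurrence theorem, applied to $\Phi(t)$, gives the following.

\begin{corollary}
Fix $t\in\R$. For $\mu$-almost every $\phi$ there are integers $n_j\to\infty$ such that $\Phi(n_jt)\phi\to\phi$ in $H^r(\T)$.
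\end{corollary}

\begin{remark}\rm
The sequence $f_N$ converges in $L^2(\mu)$ as soon as $\alpha>\frac34$, and we expect Theorem \ref{main} to hold for $\frac34<\alpha<1$. We do not prove this. Our proof also gives nothing at $\alpha=1$, where the dispersion relation has no curvature. Finally, unlike \cite[Theorems 5 and 6]{ST1}, we treat only the Galerkin scheme, and the null set in the group law may depend on $t$ and $t'$.
\end{remark}

We do not build a local Cauchy theory. We join two truncations by a path of Hamiltonian systems, each with its own invariant measure, and differentiate along the path. The derivative $w$ solves a linear equation whose coefficients are polynomials in a stationary process. After one normal form step, their time averages are controlled by Gaussian estimates at a fixed time.

The obstacle specific to $\alpha<1$ is a feedback between scales. A perturbation of the low modes rotates the phases of all the high modes, so $w$ is as rough as $u$. The high modes act back on the low ones through $2\operatorname{Re}(\ov uw)$, and this product is not defined at that regularity. We write $w=i\sum_q\varphi_qU_q+z$. Here the $U_q$ are narrow frequency pieces of the solution, the phases $\varphi_q$ solve transport equations, and $z$ has positive regularity. Since the phases are real, their contribution to $2\operatorname{Re}(\ov uw)$ cancels to leading order.

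Several ingredients are borrowed. The comparison of truncations through their invariant measures, with a logarithmic Gronwall constant, goes back to Bourgain and Bulut \cite{BB}. Our ansatz is in the spirit of paracontrolled calculus \cite{GIP} and of \cite{Br,DNY1}, and the transport character of high-low interactions was exploited in \cite{ST2}. Operator norms are bounded by the random tensor estimate of \cite{DNY2}. Normal forms along a stationary Galerkin flow are also used in \cite{Deya}, for the cubic NLS with white noise data.

Section 2 contains counting lemmas and Gaussian estimates. In Section 3 we state the bound for the linearized equation and reduce it to deterministic estimates, which are proved in Section 4. Section 5 contains the probabilistic estimates. Theorem \ref{main} is proved in Section 6.

\section{Preliminaries}

\subsection{Calculus inequalities}
Throughout,
\[
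\delta=1-\alpha\in(0,\tfrac18),\qquad \beta=\tfrac{1-3\delta}2>\tfrac5{16},\qquad \omega_n=|n|^\alpha,\qquad S(t)=e^{it|D_x|^\alpha}.
\]
We write $\jb n=1+|n|$. The numbers $K,L,M,\Lambda,\nu\ge1$ are dyadic. The \emph{shell} $M$ is $\{M\le\jb n<2M\}$, and we put $\sigma_M=M^{\delta-1}$. The sharp Fourier projectors on a set $E$, on the shell $M$, and on the shells up to $M$ are $\P_E$, $\P_M$, $\P_{\le M}$. Constants may depend on $\alpha$, on a fixed time $T$, and on a small $\eps>0$. We will use
\begin{equation}\label{conv}
\sum_a\sigma_a\sigma_{p-a}\lesssim\jb p^{2\delta-1},\qquad \sum_a\sigma_a\jb{n-a}^{2\delta-1}\lesssim\jb n^{3\delta-1}.
\end{equation}

\begin{lemma}\label{count}
Fix $k\in\Z$ and $\lambda\in\R$. Let $x\in\Z$ and $y=\pm x+k$ satisfy $\jb x\sim L$, $\jb y\sim M$ and $|\omega_x\pm\omega_y-\lambda|\le\Lambda$. Up to a constant, the number of such $x$ is at most:
\begin{itemize}
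\item[(a)] $\Lambda L^\delta$, if $L\ll M$;
\item[(b)] $\Lambda L^{1+\delta}/\jb k$, for $\omega_x-\omega_{x+k}$ with $L\sim M$;
\item[(c)] $(\Lambda L^{1+\delta})^{1/2}$, for $\omega_x+\omega_{k-x}$ with $L\sim M$; if $\jb k\ll L$ it is also at most $\Lambda L^\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
Split the range into $O(1)$ intervals on which $x$ and $y$ have constant signs. The derivative of the phase has modulus $\gtrsim L^{-\delta}$ in (a) and in the second part of (c). It has modulus $\gtrsim|k|L^{-1-\delta}$ in (b), where $k=0$ is trivial. In (c) the second derivative has modulus $\gtrsim L^{-1-\delta}$.
\end{proof}

For $n_1-n_2+n_3-n_4=0$ put $\Omega=\omega_{n_1}-\omega_{n_2}+\omega_{n_3}-\omega_{n_4}$. Two of these frequencies form an \emph{opposite pair} if they have opposite signs in this relation. The \emph{scale} of a pair is the larger of its two shells. A quadruple is \emph{balanced} if it splits into two opposite pairs, each made of frequencies of comparable size.

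\begin{lemma}\label{res}
If a quadruple is not balanced, then $\jb\Omega\gtrsim L_*^\alpha$, where $L_*$ is the smallest scale of an opposite pair.
\end{lemma}
\begin{proof}
Let $M_1\sim M_2\ge M_3\ge M_4$ be the sizes. Suppose first that $M_3\ll M_1$. If the two largest frequencies are not opposite, then $|\Omega|\sim M_1^\alpha$. If they are, they contribute $O(M_3M_1^{-\delta})\ll M_3^\alpha$ to $\Omega$. Then either $M_4\sim M_3$ or $|\Omega|\gtrsim M_3^\alpha$. Suppose now that $M_3\sim M_1$. Then either $M_4\sim M_1$, or $|\Omega|\gtrsim M_1^\alpha$ by the strict subadditivity of $x\mapsto x^\alpha$.
\end{proof}

\subsection{Probabilistic estimates}
A Gaussian polynomial of degree $d$ satisfies $\|X\|_{L^p}\le p^{d/2}\|X\|_{L^2}$ for $p\ge2$; see \cite{Simon}. We also use two standard facts, valid for $L^p$ norms with values in any normed space.

\emph{Decoupling.} A Wick polynomial of degree $d$ is bounded by $d^{d/2}$ times the multilinear form with the same coefficients in independent copies $g^{(1)},\dots,g^{(d)}$. This follows by conditioning on $d^{-1/2}\sum_jg^{(j)}$.

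\emph{Comparison.} The $L^p$ norm of a centered Gaussian vector increases with its covariance.

The next lemma is the noncommutative Khintchine inequality applied twice; see \cite{BLNV} and \cite[Proposition 4.14]{DNY2}. The \emph{flattenings} of a tensor $h_{mm'nn'}$ are the four matrices obtained by taking $m$ as a row index, $m'$ as a column index, and each of $n,n'$ as either.

\begin{lemma}\label{NCK}
Suppose that $h$ is supported on indices $O(M)$, and that $g,g'$ are independent. For $p<\infty$ and $\eps>0$, the $L^p$ norm of the operator norm of $\big(\sum_{n,n'}h_{mm'nn'}g_ng'_{n'}\big)_{m,m'}$ is at most $C_{p,\eps}M^\eps$ times the largest operator norm of a flattening.
\end{lemma}

Let $\chi:\Z\to[0,1]$ be a finitely supported Fourier multiplier. With Wick products taken with respect to $\mu$, put
\[
U=\chi u,\qquad V=\wick{|U|^2},\qquad \cN^\chi=\wick{|U|^2U},\qquad f_\chi=\tfrac12\int_\T\wick{|U|^4},
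\]
and $d\rho_\chi=Z_\chi^{-1}e^{-f_\chi}d\mu$.

\begin{lemma}\label{gibbs}
If $\chi_1=\chi_2$ on $|n|\le M$, then $\|f_{\chi_1}-f_{\chi_2}\|_{L^2(\mu)}\lesssim M^{2\delta-1/2}$. Moreover, $Z_\chi\ge1$ and $\|e^{-f_\chi}\|_{L^p(\mu)}\le C_p$ for $p<\infty$, uniformly in $\chi$.
\end{lemma}
\begin{proof}
This is Nelson's argument, as in \cite{ST1}. By \eqref{conv}, the square of the first norm is $\lesssim\sum_{|n|>M}\sigma_n\jb n^{3\delta-1}\lesssim M^{4\delta-1}$. Since $f_{\chi\Pi_M}\ge-CM^{2\delta}$, the moment bound gives $\mu(-f_\chi>2CM^{2\delta})\lesssim\exp(-cM^{1/4})$. This suffices because $2\delta<\frac14$. Jensen's inequality gives $Z_\chi\ge1$.
\end{proof}

\section{The linearized equation}

\subsection{A path between two truncations}
Fix a dyadic $N$ and an integer $N'\in(N,2N]$. For $\vartheta\in[0,1]$ let
\[
\chi=\one_{|n|\le N}+\vartheta\chi',\qquad \chi'=\one_{N<|n|\le N'}.
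\]
Let $u=u^\vartheta$ solve
\begin{equation}\label{path}
(\partial_t-i|D_x|^\alpha)u=i\chi\cN^\chi,\qquad u(0)=\Pi_{2N}\phi .
\end{equation}
This is a Hamiltonian ODE which conserves the mass. By Liouville's theorem, $u$ is stationary when $\phi$ has law $\rho_\chi$. We have $U=u_N$ for $\vartheta=0$ and $U=u_{N'}$ for $\vartheta=1$. The function $w=\chi\partial_\vartheta u$ vanishes at $t=0$ and solves
\begin{equation}\label{lin}
(\partial_t-i|D_x|^\alpha)w=i\chi^2\cT w+iF,
\end{equation}
where
\[
\cT w=2Vw+U^2\ov w,\qquad F=\chi\chi'\cN^\chi+\chi^2\,\wick{\big(2|U|^2\chi'u+U^2\ov{\chi'u}\big)} .
\]

\subsection{Blocks and their time averages}\label{blocks}
A monomial of $\cT$ has an input frequency $m'$, an output frequency $m$, and two frequencies carried by $u$. A \emph{channel} is a splitting into opposite pairs $(n,m)$ and $(n',m')$, where $n,n'$ are the frequencies of $u$. The term $Vw$ has one channel and $U^2\ov w$ has two. Let $n$, $n'$ and $m-n$ lie in the shells $M$, $L$ and $K$. The channel is \emph{narrow} if $K\le M^{5/8}$ or $K\le L^{27/40}$. Define
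\[
\varrho^L_K[v]=\P_K\,2\operatorname{Re}(\ov{\P_LU}\,v),\qquad \cT^{\rm n}v=2\sum_{\rm narrow}\P_MU\cdot\varrho_K^L[v],\qquad \cT^{\rm r}=\cT-\cT^{\rm n}.
\]
The operator $\cT^{\rm r}$ has three parts. It contains the Wick monomials of $\cT$ with no narrow channel. It contains, with a minus sign, those with two narrow channels. It also contains a Fourier multiplier of size $O(\jb m^{\delta-13/40})$, which arises because $\cT^{\rm n}$ is not Wick ordered.

A set is \emph{admissible} if it is an interval in a shell, or the intersection of such an interval with $\{n:\lfloor n/\ell\rfloor\equiv j\bmod10\}$ for some dyadic $\ell$ and some $j$. Put
\[
\|v\|_*=\sup_{t\in\R}\jb t^{-1}\|S(t)v\|_{L^\infty},\qquad V^{(L)}=\wick{|\P_{\le L}U|^2}-\wick{|\P_{\le L/2}U|^2}.
\]
We now list five kinds of polynomials $G(u)$, called \emph{blocks}. Each comes with a norm and a function $\A(\Lambda)$. In the list, $M$ is the largest shell occurring in the block. We write $M_u$ for the largest shell carried by $u$.

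\smallskip\noindent\textbf{Cubic blocks.} These are the parts of $\cN^\chi$ or $F$ with $n_j$ in a shell $N_j$ for $j\le3$, and output $n_4$ in an admissible subset $E$ of a shell $N_4$. The norm is $\|\cdot\|_*$. With $L=\min(\max(N_1,N_2),\max(N_2,N_3))$,
\[
\A(\Lambda)=(\sigma_{N_4}|E|)^{1/2}L^{-\beta}\min(\Lambda,L^\alpha,N_4^\alpha)^{1/2}.
\]

\noindent\textbf{Density blocks.} These are the functions $\P_KV^{(L)}$, with the $L^\infty$ norm and
\[
\A(\Lambda)=\min(L^{-\beta}\Lambda^{1/2},L^{\delta-1/2}K^{1/2}).
\]

The other blocks are the parts of $\cT^{\rm r}$ in which the shells of the four frequencies, and of $m-n$ in each channel, are fixed. They carry the operator norm on $L^2$.

\smallskip\noindent\textbf{Potential blocks.} These are the parts of $2V^{(L)}w$ with $L\ll M$. Here
\[
\A(\Lambda)=L^{-\beta}\min(\Lambda,L^\alpha)^{1/2}.
\]

\noindent\textbf{Local blocks.} These have two narrow channels, and $\A=M^{\delta-13/40}$.

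\smallskip\noindent\textbf{Wide blocks.} These are all the others. Take the channel with the smallest $K$. Let $M_o$ and $M_i$ be the scales of its pairs $(n,m)$ and $(n',m')$, and let $L=\min(M_o,M_i)$. Then
\begin{equation}\label{wide}
M_o^{5/8}+M_i^{27/40}\lesssim K\lesssim L .
\end{equation}
We define $\A(\Lambda)$ as the minimum of $M^\delta$ and
\[
M^{\delta/2}L^{\delta-1/2}\Lambda^{1/2}+\min\big(M^\delta L^\delta K^{-1}\Lambda,\ M^{\delta/2}L^\delta K^{-1/2}\Lambda^{1/2}\big).
\]

Let $\wt G(t)$ be $S(-t)G(u(t))$ for a cubic block, $G(u(t))$ for a density block, and $S(-t)G(u(t))S(t)$ for an operator block. For intervals $I$, put
\[
[G]_\Lambda=\sup_{I\subset[0,T],\ |I|\le1/\Lambda}\Lambda\Big\|\int_I\wt G(t)\,dt\Big\|.
\]
Let $\K_M$ be the best constant in the inequalities
\begin{equation}\label{K}
[G]_\Lambda\le\K_MM^\eps\A(\max(\Lambda,M_u^\delta)),\qquad \sup_{0\le t\le T}\|\P_Eu(t)\|_*\le\K_MM^\eps(\sigma_M|E|)^{1/2}.
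\end{equation}
They are required for all $\Lambda$, all blocks with largest shell $M$, and all admissible $E$ in the shell $M$. Only $M\lesssim N$ occur. Put $\K=\max(1,\sup_M\K_M)$.

\begin{proposition}\label{proba}
For all $\eps>0$ and $p<\infty$, we have $\|\K_M\|_{L^p(\rho_\chi)}\le C_pM^{-\eps/2}$, uniformly in $N,N',\vartheta$.
\end{proposition}

\begin{proposition}\label{stab}
Let $s=\frac1{15}$, and let $\eps$ be small in terms of $\alpha$. There is $C$ such that, for all $\phi,N,N',\vartheta$,
\[
\|\partial_\vartheta U\|_{L^2([0,T];H^{-s})}\le \exp(C\K^C)\,N^{-\eps}.
\]
\end{proposition}

Proposition \ref{proba} is proved in Section 5. We now set up the proof of Proposition \ref{stab}.

\subsection{The ansatz}
Let $b=\frac12-\eps$. The space $X^{s,b}$ has the norm $\|\jb n^s\jb{\tau-\omega_n}^b\wh v\|_{L^2_\tau\ell^2_n}$. For the densities we use $Y^+=H^{1/5}_tL^2_x$ and
\[
\|a\|_Y=\|\Upsilon^{-1}\wh a\|_{L^2_\tau\ell^2_k},\qquad \Upsilon(\tau,k)=\jb\tau^{-1/5}+\jb k^{-5/16}\min(\jb\tau,\jb k)^{1/2}.
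\]
Let $\gamma\ge1$, to be chosen later, and put
\[
w_\gamma=\one_{[0,T]}e^{-\gamma t}w,\qquad a=\sum_{K,L}\varrho_K^L[w_\gamma],\qquad a^+=\sum_{K\le L^{27/40}}\varrho_K^L[w_\gamma].
\]
Also put $V_M=\one_{[0,T]}e^{-\gamma t}\sum_{L\le M^{5/8}}V^{(L)}$.

The \emph{singular points} of the shell $M$ are $\pm M,\pm2M,\pm N,\pm N'$. For $M$ larger than a constant, the \emph{cells} of the shell are the dyadic intervals $q$ of length in $[M^{1/2},2M^{1/2})$ which it contains and which lie at distance at least $10M^{1/2}$ from these points. The rest of any shell consists of $O(1)$ intervals of length $O(M^{1/2})$. Near a cell, $\chi$ and $\chi'$ take constant values $\chi_q$ and $\chi_q'$. Let $\omega'_q$ be the derivative of $|\xi|^\alpha$ at a point $n_q\in q$, and let $U_q=\P_qU$.

Define the real functions $\varphi_q$, vanishing for $t\le0$, by
\begin{equation}\label{phase}
(\partial_t+\gamma-\omega_q'\partial_x)\varphi_q=2h_q,\qquad h_q=\P_{\le M^{1/2}}\big(\chi_q^2a+2\chi_q\chi'_qV_M\big).
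\end{equation}
Set
\[
w^\flat=i\one_{[0,T]}\sum_q\varphi_qU_q,\qquad z=w_\gamma-w^\flat .
\]
By \eqref{path} and \eqref{lin}, $z(0)=0$ and $(\partial_t+\gamma-i|D_x|^\alpha)z=\mathcal S_1+\mathcal S_2+\mathcal S_3$ on $[0,T]$, where
\begin{align*}
\mathcal S_1&=i\chi^2\cT^{\rm n}w_\gamma+ie^{-\gamma t}F-2i\sum_qh_qU_q,\\
\mathcal S_2&=i\chi^2\cT^{\rm r}z,\\
\mathcal S_3&=i\chi^2\cT^{\rm r}w^\flat+\sum_q\varphi_q\P_q\chi^2\cN^\chi-\sum_q\mathcal E_q,
\end{align*}
and $\mathcal E_q=\big([|D_x|^\alpha,\varphi_q]+i\omega'_q(\partial_x\varphi_q)\big)U_q$. Put
\[
\mathbf x=\|z\|_{X^{s,b}},\qquad \mathbf y=\|a\|_Y+\|a^+\|_{Y^+},\qquad \mathbf m=\gamma^{-\eps/2}\mathbf y+N^{-\eps}.
\]
These quantities are finite, since $z$, $a$ and $a^+$ have finitely many modes and are piecewise $H^1$ in time.

\begin{proposition}\label{det}
Uniformly in $\gamma\ge1$,
\begin{align}
\mathbf y+\|w^\flat\|_{L^2_tH^{-s}}&\lesssim\K^C(\mathbf x+\mathbf m),\label{det1}\\
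\sum_{j=1}^3\|\one_{[0,T]}\mathcal S_j\|_{X^{s,-b}}&\lesssim\K^C(\mathbf x+\mathbf y+N^{-\eps}).\label{det2}
\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{stab}]
The multiplier $(\gamma+i(\tau-\omega_n))^{-1}$ maps $X^{s,-b}$ to $X^{s,b}$ with norm $O(\gamma^{-2\eps})$. Since $b<\frac12$, multiplication by $\one_{[0,T]}$ is bounded on $X^{s,\pm b}$. Hence \eqref{det2} gives
\[
\mathbf x\lesssim\gamma^{-2\eps}\K^C(\mathbf x+\mathbf y+N^{-\eps}).
\]
Take $\gamma=C_1\K^{C_1}$ with $C_1$ large. Together with \eqref{det1}, this yields $\mathbf x+\mathbf y\lesssim\K^CN^{-\eps}$, and then $\|w\|_{L^2([0,T];H^{-s})}\lesssim e^{\gamma T}\K^CN^{-\eps}$. Finally $\partial_\vartheta U=w+\chi'u$, and $\|\chi'u\|_{H^{-s}}\lesssim\K N^{\eps+\delta/2-s}$ by \eqref{K}.
\end{proof}

\section{Deterministic estimates}

In this section we prove Proposition \ref{det}. We write $A\la B$ for $A\lesssim\K^CM^{C\eps}B$, where $M$ is the largest frequency involved and the constant in $M^{C\eps}$ is absolute. Each dyadic piece will be bounded by a negative power of that frequency, so the pieces can be summed when $\eps$ is small. Pieces with bounded frequencies are trivial. We use $\beta>\frac5{16}$ and
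\begin{equation}\label{num}
\tfrac\delta2+\tfrac1{240}<s<\tfrac9{128},\qquad s+\tfrac\delta2<0.13,\qquad s+\tfrac{4\delta}7<0.1381,\qquad s+\delta<\tfrac{25}{128}.
\end{equation}

Let $Q_\nu$ and $T_\Lambda$ be smooth projectors on $\jb{\tau-\omega_n}\sim\nu$ and $\jb\tau\sim\Lambda$. Put
\[
R_M=M^{\delta/7},\qquad \|v\|_{(M)}=\|\jb{(\tau-\omega_n)/R_M}^b\,\wh v\|_{L^2_\tau\ell^2_n}\le\|v\|_{X^{0,b}}.
\]
Multiplication by $\one_{[0,T]}$ is bounded for this norm, uniformly in $M$.

\subsection{Estimates for the blocks}
Extend the blocks by zero outside $[0,T]$. Summation by parts shows that the convolution of $\wt G$ with an approximate identity at time scale $1/\Lambda$ is $O([G]_\Lambda)$, and decays rapidly away from $[0,T]$. The same holds for $e^{-\gamma t}\wt G$, uniformly in $\gamma$.

\begin{lemma}\label{ops}
With the notation of Section \ref{blocks}, a cubic block satisfies
\[
\|G\|_{X^{0,-b}}\la N_4^{\delta/2}L^{-\beta}M^{\delta/2}.
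\]
An operator block satisfies $\|Gv\|_{X^{0,-b}}\la\mathsf B\|v\|_{(M)}$, where
\[
\mathsf B=\begin{cases}L^{-\beta}M^{\delta/2}&\text{(potential)},\\ M^{\delta-13/40}&\text{(local)},\\ M^\delta L^{\delta-1/2}+M^{4\delta/7}L^\delta K^{-1/2}&\text{(wide)}.\end{cases}
\]
The sum of all potential blocks maps $X^{s,b}$ to $X^{s,-b}$ with norm $O(\K)$. Finally, $\|V_M\|_Y\lesssim\K$.
\end{lemma}
\begin{proof}
Only time frequencies $O(\max(\nu,\nu'))$ of $\wt G$ contribute to the pairing below. Hence
\begin{equation}\label{pair}
|\langle GQ_\nu v,Q_{\nu'}\psi\rangle|\la\A(\max(\nu,\nu',M_u^\delta))\,\|Q_\nu v\|_{L^2}\|Q_{\nu'}\psi\|_{L^2}.
\end{equation}
The function $\A$ is constant for $\Lambda\gtrsim M$. So in the sum over $\nu,\nu'$ we may replace $b$ by $\frac12$, at the cost of $M^{C\eps}$. This gives the bound
\[
\A(M^\delta)+R_M^{1/2}\sup_\Lambda\Lambda^{-1/2}\A(\Lambda),
\]
which is $\lesssim\mathsf B$. For wide blocks we have used $K\gtrsim M^{3\delta}$. Cubic blocks are treated in the same way.

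For a potential block and $v\in X^{0,b}$, \eqref{pair} gives the bound $L^{2\delta-1/2}M^{C\eps}$. This is summable over $L>M^\delta$. For $L\le M^\delta$, multiplication by $V^{(L)}$ changes $\omega_n$ by $O(1)$. Then \eqref{pair} follows from the bound on density blocks, with the loss $L^{C\eps}$ only. We sum over $L$, and use almost orthogonality in $M$.

Finally consider $T_\Lambda\P_KV^{(L)}$, where $K\lesssim L$. For $\Lambda\le K$ its $L^2$ norm is $\la L^{-\beta}\max(\Lambda,L^\delta)^{1/2}$. The part $\Lambda>K$ has $L^2$ norm $\la L^{\delta-1/2}K^{1/2}$. Both bounds are $\lesssim L^{-\kappa}\Upsilon$ for some $\kappa>0$.
\end{proof}

\subsection{A bilinear estimate}
Extend $S(-t)u(t)$ by constants outside $[0,T]$, and multiply it by a smooth cutoff equal to $1$ on $[0,T]$. In this section $u$ and $U$ denote the corresponding extensions.

Let $E$ be an admissible subset of the shell $M$. On $[0,T]$, the derivative of $S(-t)\P_Eu$ is a sum of cubic blocks. Note that $L^{-\beta}\min(\Lambda,L^\alpha)^{1/2}\le\Lambda^{\delta/\alpha}\le\Lambda^{1/7}$, and that the blocks with $L\gg M$ form a convergent series. Hence, by \eqref{K}, the increments of $S(-t)\P_Eu$ over time $1/\nu$ are
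\[
\la(\sigma_M|E|)^{1/2}\,\nu^{-1}\max(\nu,M^\delta)^{1/7}
\]
in the norm $\|\cdot\|_*$. It follows that
\begin{equation}\label{mod}
\|Q_\nu\P_Eu\|_{L^\infty_{t,x}}\la(\sigma_M|E|)^{1/2}\min(1,R_M/\nu)^{1/2}.
\end{equation}
The same bound holds for $U$ and $\chi'u$, and so does the next lemma.

\begin{lemma}\label{bil}
Let $E$ be an admissible subset of the shell $M$. Put $\Theta=\jb{KM^{-\delta}}$ and $B=\|T_\Lambda\P_K(\ov{\P_Eu}\,v)\|_{L^2_{t,x}}$. Then
\begin{align}
B&\la M^{\delta/2}\Big[\Big(\frac KM\Big)^{1/2}\one_{\Lambda\sim\Theta}+\Big\langle\frac{\Theta+\Lambda}{R_M}\Big\rangle^{-b+\eps}\Big]\|v\|_{(M)}&&\text{if }K\ll M,\label{b1}\\
B&\la\min\big(K^{\delta/2},K^{\delta-1/2}\max(\Lambda,R_K)^{1/2}\big)\|v\|_{(K)}&&\text{if }K\gtrsim M.\label{b2}
\end{align}
\end{lemma}
\begin{proof}
Consider $Q_\nu\P_Eu$ and $Q_{\nu'}v$, and put $\nu_*=\max(\nu,\nu')$. If $u$ has frequency $n$ and the product has spatial frequency $k$, the time frequency of the product is $\omega_{n+k}-\omega_n+O(\nu_*)$.

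Let $K\ll M$. Then $\jb{\omega_{n+k}-\omega_n}\sim\Theta$, so either $\Lambda\sim\Theta$ or $\nu_*\gtrsim\Theta+\Lambda$. In the second case we put $u$ in $L^\infty$ by \eqref{mod}.

In the first case we cut the shell into intervals of length
\[
\ell=\min\big(M,\max(K,\nu_*M/\Theta)\big).
\]
If $\ell\ll M$, the derivative of $\omega_{n+k}-\omega_n$ in $n$ has size $\Theta/M$. So for each $k$ the contributions of the intervals have boundedly overlapping time frequencies. Since $\ell\ge K$, the intervals also interact with boundedly overlapping pieces of $v$. Applying \eqref{mod} on each interval gives the factor
\[
(\sigma_M\ell)^{1/2}\lesssim M^{\delta/2}\big[(K/M)^{1/2}+\min(1,\nu_*/\Theta)^{1/2}\big].
\]
Summing over $\nu,\nu'$ proves \eqref{b1}.

Let $K\gtrsim M$ and $\Lambda_*=\max(\Lambda,\nu_*)$. The factor $K^{\delta/2}$ is always available, and it is at most $CK^{\delta-1/2}\Lambda_*^{1/2}$ unless $\Lambda_*\ll K^\alpha$. In that case the frequency $m=n+k$ of $v$ satisfies $\big||m|-|n|\big|\lesssim\Lambda_*K^\delta\ll K$. Hence $M\sim K$ and $|m+n|\lesssim\Lambda_*K^\delta$. Intervals of this length give almost orthogonal values of $k$, and \eqref{mod} gives the factor $(\sigma_K\Lambda_*K^\delta)^{1/2}=K^{\delta-1/2}\Lambda_*^{1/2}$. Summing proves \eqref{b2}.
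\end{proof}

\subsection{The phases}
Let $\psi=(\psi_q)$ be a family indexed by cells of the shell $M$, with spatial frequencies $O(M^{1/2})$. Put
\[
\tn\psi^2=\sigma_MM^{1/2}\sum_q\|\jb{\tau-k\omega_q'}^b\,\wh\psi_q\|_{L^2_\tau\ell^2_k}^2 .
\]
For $n\in q$ and $|k|\lesssim M^{1/2}$ we have $\omega_{n+k}-\omega_n-k\omega_q'=O(1)$. Hence the modulation of a product is, up to $O(1)$, the sum of $\tau-k\omega'_q$ and the modulation of the other factor. Products with different $q$ are almost orthogonal. Put $\psi_q$ in $L^2$ and the other factor in $L^\infty$. Using \eqref{mod}, and arguing as for \eqref{pair}, we get
\begin{equation}\label{prod}
\Big\|\sum_q\psi_qU_q\Big\|_{(M)}\la\tn\psi,\qquad \Big\|\sum_q\psi_q\P_qG\Big\|_{X^{0,-b}}\la L^{-\beta}M_u^{\delta/2}\tn\psi
\end{equation}
for every cubic block $G$.

Let $\ell$ be dyadic with $10M^{1/2}\le\ell\ll M$, and let $J$ run over the dyadic intervals of length $\ell$. Call $J$ \emph{interior} if it lies in the shell, at distance at least $20\ell$ from the singular points. Write $q\sim J$ if $q$ is a cell of the shell within $5\ell$ of $J$.

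\begin{lemma}\label{freeze}
On the shell $M$ we have $\tn\varphi\la M^{\delta/2}\mathbf m$. There are real functions $\varphi^J$ with frequencies $O(M^{1/2})$, equal to zero unless $J$ is interior, such that
\begin{equation}\label{fr}
\sum_J\tn{(\varphi_q-\varphi^J)_{q\sim J}}^2\la\ell M^{-13/16}\mathbf m^2 .
\end{equation}
The same bound holds for $\tn\varphi^2$ restricted to any $O(\ell M^{-1/2})$ cells. Moreover,
\[
\Big\|\one_{[0,T]}\sum_q\mathcal E_q\Big\|_{L^2}\la M^{-5/32}\mathbf m .
\]
\end{lemma}
\begin{proof}
We have $\wh\varphi_q=2(\gamma+iy_q)^{-1}\wh h_q$ with $y_q=\tau-k\omega_q'$, and
\[
\jb{y_q}^{2b}|\gamma+iy_q|^{-2}\lesssim\gamma^{-\eps}\jb{y_q}^{-1-\eps}.
\]
The term $V_M$ occurs in $h_q$ only for $M\sim N$. So, by Lemma \ref{ops}, the functions $|\wh h_q|$ have a common majorant $\wh h$ with $\gamma^{-\eps/2}\|h\|_Y\la\mathbf m$.

Put $\Theta_k=\jb{kM^{-\delta}}$. For $|k|\lesssim M^{1/2}$ the numbers $k\omega_q'$ are $O(\Theta_k)$, with spacing $\sim|k|M^{-1/2-\delta}\lesssim1$. Hence
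\begin{equation}\label{wt}
\frac{\Upsilon^2}{\jb{y_q}}\lesssim1+\Theta_k\jb k^{-5/8}\lesssim M^{3/16-\delta},\qquad \sum_q\frac{\Upsilon^2}{\jb{y_q}^{1+\eps}}\lesssim M^{1/2}\big(\Theta_k^{-1}+\jb k^{-5/8}\big).
\end{equation}
The second inequality gives $\tn\varphi\la M^{\delta/2}\mathbf m$. The first gives the bound for $O(\ell M^{-1/2})$ cells, and therefore handles the non-interior $J$.

For interior $J$, let $\varphi^J$ be the part $|k|\le M^{1+\delta}/\ell$ of $\varphi_{q(J)}$, for some cell $q(J)\subset J$. All cells $q\sim J$ have the same $h_q$. So the multiplier defining $\varphi_q-\varphi^J$ is that of $\varphi_q$ times
\[
O\big(\min(1,|k|\ell M^{-1-\delta})\big)=O\big((\ell\Theta_k/M)^{1/2}\big).
\]
Now \eqref{wt} gives \eqref{fr}.

Finally, expand the symbol $\omega_{n+k}-\omega_n-k\omega'_q$ of $\mathcal E_q$ in a power series in $k$ and $n-n_q$. Every term contains $k$ and has degree at least two. Bernstein's inequality gives
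\[
\|\mathcal E_q\|_{L^2}\lesssim M^{-1/2-\delta}\|\partial_x\varphi_q\|_{L^2}\|U_q\|_{L^\infty}.
\]
The factor $|k|M^{-1/2-\delta}$ is the one met above with $\ell\sim M^{1/2}$, so the same computation applies.
\end{proof}

In particular,
\begin{equation}\label{flat}
\|\P_Mw^\flat\|_{(M)}\la M^{\delta/2}\mathbf m ,
\end{equation}
which gives the bound for $w^\flat$ in \eqref{det1}.

\subsection{The densities: proof of \eqref{det1}}
We estimate $\varrho_K^L[w_\gamma]$, normalizing $\mathbf x+\mathbf m=1$. By \eqref{flat}, $\|\P_Mw_\gamma\|_{(M)}\la M^{\delta/2}$. Put $\Theta=\jb{KL^{-\delta}}$.

\smallskip\noindent$\bullet$ \textbf{Case 1: $K\gtrsim L$.} By \eqref{b2},
\[
\|T_\Lambda\varrho_K^L\|_{L^2}\la K^{-\beta}\max(\Lambda,R_K)^{1/2}.
\]
We use this for $\Lambda\le K$. For $\Lambda>K$ we use $\|\varrho_K^L\|_{L^2}\la K^\delta$. The $Y$ norm is therefore bounded by a negative power of $K$.

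\smallskip\noindent$\bullet$ \textbf{Case 2: $L^{27/40}<K\ll L$.} By \eqref{b1},
\[
\|T_\Lambda\varrho_K^L\|_{L^2}\la L^{-\beta}\Lambda^{1/2}\one_{\Lambda\sim\Theta}+L^{15\delta/14}\Theta^{-0.28}\Lambda^{-0.21}.
\]
Here $L^{0.55}\le\Theta\lesssim K$, and $\frac{15\delta}{14}<0.134<0.55\cdot0.28$. So the $Y$ norm is bounded by a negative power of $L$.

\smallskip\noindent$\bullet$ \textbf{Case 3: $K\le L^{27/40}$.} This is where the cancellation is used. We claim that $\varrho_K^L[w_\gamma]$ is a sum of $O(1)$ terms
\begin{equation}\label{canc}
\P_K\,2\operatorname{Re}(\ov{\P_EU}\,e),\qquad \|e\|_{(L)}\la L^{-s},
\end{equation}
with $E$ admissible in the shell $L$. For the contribution of $z$ this is clear.

For $w^\flat$, take $\ell$ a large multiple of $\max(K,L^{1/2})$, and write $U_J=\P_J\P_LU$. Only intervals $J,J'$ that are equal or adjacent interact. Let $J\wedge J'$ be the leftmost of the two. Since the $\varphi^J$ are real,
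\[
\sum_{J,J'\text{ equal or adjacent}}\varphi^{J\wedge J'}\operatorname{Re}\big(i\,\ov{U_J}\,U_{J'}\big)=0 .
\]
Thus, on $[0,T]$,
\[
\varrho_K^L[w^\flat]=\P_K\sum_{J,J'}2\operatorname{Re}\big(\ov{U_J}\,e_{J,J'}\big),\qquad e_{J,J'}=i\sum_{q\subset J'}(\varphi_q-\varphi^{J\wedge J'})U_q .
\]
This includes $O(\ell L^{-1/2})$ cells of the neighbouring shells, for which nothing is subtracted.

Fix the position of $J'$ relative to $J$, and let $J$ run over one class modulo $10$. The sum then has the form \eqref{canc}, with $e=\one_{[0,T]}\sum_Je_{J,J'}$. By \eqref{prod} and Lemma \ref{freeze},
\[
\|e\|_{(L)}\la\ell^{1/2}L^{-13/32}\lesssim L^{-11/160}\le L^{-s}.
\]
This proves the claim.

Now \eqref{b1} and \eqref{num} give
\[
\|T_\Lambda\varrho_K^L\|_{L^2}\la L^{-1/240}\big[L^{-13/80}\one_{\Lambda\sim\Theta}+(R_L/\Lambda)^{0.21}\big].
\]
We have $\Theta^{0.21}\lesssim L^{0.142}\le L^{13/80}$ and $R_L^{0.21}\le L^{0.00375}$. So the $Y^+$ norm, and with it the $Y$ norm, is bounded by a negative power of $L$.

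Summing the three cases proves \eqref{det1}.

\subsection{The sources: proof of \eqref{det2}}
All norms in this subsection are $X^{s,-b}$ norms on $[0,T]$.

\smallskip\noindent$\bullet$ \textbf{The term $\mathcal S_1$.} First split the forcing. Its cubic blocks all have $M\sim N$. Those with $L\gtrsim N^{5/8}$ contribute $\la N^{s+\delta-5\beta/8}$ by Lemma \ref{ops}, and this exponent is negative by \eqref{num}. The rest of $e^{-\gamma t}F$ is
\[
2\sum_{M\sim N}\big[\chi\chi'(V_M\P_MU)+\chi^2(V_M\P_M\chi'u)\big].
\]
Next,
\[
\cT^{\rm n}w_\gamma=2\sum_M\P_MU\Big(\sum_{K\le M^{5/8}}\P_Ka+\sum_{K>M^{5/8}}\P_Ka^+\Big).
\]
In these two expressions, the parts with $K\le M^{1/2}$ and with the frequency of $u$ in a cell are cancelled exactly by $2\sum_qh_qU_q$. What remains are products of a piece of $u$ in the shell $M$ with $\P_Kd$, where $d$ is $a$, $a^+$ or $V_M$. Normalize $d$ in $Y$, or in $Y^+$ when $d=a^+$. It suffices to gain a power of $\max(M,K)$.

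Suppose that $K\le M^{1/2}$. Then $u$ is restricted to $O(1)$ intervals of length $O(M^{1/2})$. Since $\|\P_Kd\|_{L^2}\lesssim K^{3/16}$, we get
\[
M^s(\sigma_MM^{1/2})^{1/2}M^{3/32}=M^{s+\delta/2-5/32}.
\]

In the other cases we use duality and Lemma \ref{bil}, and sum over $\Lambda$. Suppose that $M^{1/2}<K\lesssim M^{5/8}$. Then $\Theta\ge M^{3/8}$, and \eqref{b1} gives
\begin{multline*}
M^{s+\delta/2}(K/M)^{1/2}\big(1+K^{-5/16}\Theta^{1/2}\big)+M^{s+4\delta/7}\big(\Theta^{-1/2}+K^{-5/16}\big)\\
\lesssim M^{s+\delta/2-3/16}+M^{s-9/128}+M^{s+4\delta/7-5/32}.
\end{multline*}

Suppose that $K>M^{5/8}$ and $d=a^+$. If $K\ll M$, then \eqref{b1} gives
\[
M^{s+\delta/2}(K/M)^{1/2}\Theta^{-1/5}+M^{s+4\delta/7}\Theta^{-1/2}\lesssim M^{s+\delta/2-\alpha/5}+M^{s+4\delta/7-1/4}.
\]
If $K\gtrsim M$, then \eqref{b2} gives $K^{s+\delta/2-\alpha/5}$, the worst value being $\Lambda\sim K^\alpha$.

All these exponents are negative by \eqref{num}. So $\mathcal S_1$ has norm $\lesssim\K^C(\mathbf y+N^{-\eps})$.

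\smallskip\noindent$\bullet$ \textbf{Local and wide blocks in $\mathcal S_2$ and $\mathcal S_3$.} We treat $z$ and $w^\flat$ together, using only that the input in a shell $M'$ has norm $\la M'^{\delta/2}(\mathbf x+\mathbf m)$. The local blocks and the multiplier in $\cT^{\rm r}$ give the factor $M^{s+3\delta/2-13/40}$.

A wide block gives $M_o^sM_i^{\delta/2}\mathsf B$, which we bound by \eqref{wide}. If $M_o\ge M_i$, it is
\begin{multline*}
M_o^{s+\delta}M_i^{-\beta}+M_o^{s+4\delta/7}M_i^{3\delta/2}K^{-1/2}\\
\lesssim M_o^{s+\delta-25/128}+K^{\frac85\cdot0.1381+\frac{40}{27}\cdot\frac3{16}-\frac12}.
\end{multline*}
The last exponent is less than $-0.001$. If $M_i\ge M_o$, it is
\[
M_i^{3\delta/2}M_o^{s+\delta-1/2}+M_i^{15\delta/14}M_o^{s+\delta}K^{-1/2}\lesssim K^{0.278-0.308}+K^{0.483-0.5}.
\]
In each case we gain a power of $M$.

\smallskip\noindent$\bullet$ \textbf{The remaining terms.} The potential blocks in $\mathcal S_2$ are covered by Lemma \ref{ops}. Consider the part of $\mathcal S_3$ coming from the cells of the shell $M$, and normalize $\mathbf m=1$. The errors $\mathcal E_q$ give $M^{s-5/32}$.

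Take the potential blocks with $L>M^{5/8}$, and the cubic blocks of $\cN^\chi$ with $L>M^{5/8}$. By Lemma \ref{ops}, \eqref{prod} and \eqref{flat}, they give
\[
M^{s+\delta/2}L^{-\beta}\max(M,L)^{\delta/2},
\]
which is summable by \eqref{num}.

The other cubic blocks add up to $2\sum_{L\le M^{5/8}}V^{(L)}U$. So it remains to estimate, for $L\le M^{5/8}$, the commutator
\[
\mathcal C_L=\sum_q\Big[\varphi_q\P_q\chi^2(V^{(L)}U)-\chi^2(V^{(L)}\varphi_qU_q)\Big].
\]
Take $\ell$ a large multiple of $\max(L,M^{1/2})$. Only cells $q\sim J$ contribute to $\P_J\mathcal C_L$. If $J$ is interior, these cells cover a neighbourhood of $J$ on which $\chi$ is constant. Then $\P_J\mathcal C_L$ would vanish if all the $\varphi_q$ were equal. Hence, for every $J$, we may replace $\varphi_q$ by $\varphi_q-\varphi^J$ in $\P_J\mathcal C_L$.

We now bound the two terms separately, by \eqref{prod} and Lemma \ref{ops}, and sum over $J$ in $\ell^2$ using \eqref{fr}. The result is
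\[
\|\mathcal C_L\|_{X^{s,-b}}\la M^s\,\ell^{1/2}M^{-13/32}\,L^{-\beta}M^{\delta/2}\lesssim M^{s+\delta/2-5/32},
\]
since $\ell^{1/2}L^{-\beta}\lesssim M^{1/4}$. This completes the proof of Proposition \ref{det}. \qed

\section{Probabilistic estimates}

In this section we prove Proposition \ref{proba}. Here $\la$ allows a loss $C_{\eps'}M^{\eps'}$ for every $\eps'>0$.

Each monomial of a block has a phase $\Omega$. For a density block it is $\omega_{n_1}-\omega_{n_2}$. Define the \emph{size} of a cubic or density polynomial as the square root of the sum, over its monomials, of $|\text{coefficient}|^2\prod_j\sigma_{n_j}$. Define the size of an operator as the largest norm of a flattening of $|\text{coefficient}|\,(\sigma_n\sigma_{n'})^{1/2}$.

In all cases the $L^p(\mu)$ norm is $\la$ the size, and the same holds for the decoupled polynomial. For operators this is Lemma \ref{NCK}. For functions it follows from the orthogonality of distinct Fourier coefficients in $L^2(\mu)$, the moment bound, and Bernstein's inequality.

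\subsection{The resonant part}
\begin{lemma}\label{size}
The part $|\Omega|\le\Lambda$ of a block has size $\la\A(\Lambda)$.
\end{lemma}
\begin{proof}
\emph{Cubic blocks.} We show that, for fixed $n_4$,
\begin{equation}\label{cub}
\sum_{|\Omega|\le\Lambda}\sigma_{n_1}\sigma_{n_2}\sigma_{n_3}\la\sigma_{n_4}L^{-2\beta}\min(\Lambda,L^\alpha,N_4^\alpha).
\end{equation}
The two smallest inputs are $O(L)$, so the unrestricted sum is $\lesssim\sigma_{M_u}L^{2\delta}$. Either $M_u\sim N_4$, or $M_u\sim L\gg N_4$. In both cases this bound is $\lesssim\sigma_{n_4}L^{-2\beta}\min(L,N_4)^\alpha$. By Lemma \ref{res}, it suffices unless the quadruple is balanced.

In the balanced case, $n_2$ and one of $n_1,n_3$ have a common size $L'\gtrsim L$, and the remaining input has size $N_4$. Lemma \ref{count}(b), summed over $k$, gives $\sigma_{n_4}\sigma_{L'}^2\Lambda L'^{1+\delta}$ up to a logarithm. This proves \eqref{cub}.

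\emph{Density blocks.} The unrestricted sum is $\lesssim KL^{2\delta-1}$. If the two frequencies are comparable, use Lemma \ref{count}(b). Otherwise $|\Omega|\sim L^\alpha$.

\emph{Operator blocks.} By conservation of momentum, each flattening is a direct sum of matrices. Within one of them, changing a frequency of $u$ moves exactly one of $m,m'$. The four flattenings correspond to the four possible choices. Unless we mention Schur's test, we bound each matrix by its Hilbert--Schmidt norm, whose square is $\sum\sigma_n\sigma_{n'}$.

For a potential block, apply Lemma \ref{count}(a) to the larger frequency of $u$, and sum over the other one. This gives $\sigma_L\Lambda L^{2\delta}=\Lambda L^{-2\beta}$, while the unrestricted sum is $L^{2\delta}$.

In a local block, all frequencies are within $O(M^{27/40})$ of each other. Cut the shell into intervals of that length, which are almost orthogonal. On each of them the size is $\lesssim\sigma_MM^{27/40}$.

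For a wide block the unrestricted size is $\lesssim(ML)^{\delta/2}$. This suffices if $\Lambda\gtrsim L^\alpha$. By Lemma \ref{res}, three cases remain.

(i) \emph{The frequencies of $u$ form an opposite pair of size $M$, and $m,m'$ are much smaller.} Then $L\sim M$. If $m$ or $m'$ is fixed, Lemma \ref{count}(b), summed over $k$, gives $\sigma_M^2\Lambda M^{1+\delta}$ up to a logarithm. In the other two flattenings, one frequency of $u$ takes $O(M)$ values and Lemma \ref{count}(a) applies to the other. The bound is the same.

(ii) \emph{The two pairs of the channel consist of frequencies of sizes $M$ and $L\ll M$.} Let $x$ and $y$ be the small and the large frequency of $u$. If $x$ moves the large one of $m,m'$, Lemma \ref{count}(a) gives $M^\delta\sigma_L\Lambda L^\delta$. If $x$ and $y$ both move the small one, Lemma \ref{count}(b), summed over $k$, gives $\sigma_M\sigma_L\Lambda L^{1+\delta}$ up to a logarithm, which is smaller.

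In the last flattening $k=m-n$ is fixed. By Lemma \ref{count}(b), the squared Hilbert--Schmidt norm is $\lesssim M^\delta L^{2\delta}\Lambda/K$. Schur's test bounds the norm itself by $CM^\delta L^\delta\Lambda/K$.

(iii) \emph{All four frequencies have size $M$.} If $m$ or $m'$ is fixed, there are $\la\Lambda M^{1+\delta}$ quadruples, by Lemma \ref{count}(b). If $m-n$ is fixed in a channel, argue as at the end of (ii). Otherwise the sums of two non-opposite pairs are fixed. Then Schur's test and Lemma \ref{count}(c) bound the norm by $C\sigma_M(\Lambda M^{1+\delta})^{1/2}$.
\end{proof}

\subsection{The normal form}
Let $G$ be a block which is not local, and let $M_u^\delta\le\Lambda\lesssim M$. Let $G^{\le}$ be its part $|\Omega|\le\Lambda$. Let $H$ be the remaining part, with each coefficient divided by $i\Omega$. Put $\mathcal LH=dH(u)[i\chi\cN^\chi]$. By \eqref{path},
\begin{equation}\label{nf}
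\wt G=\wt{G^{\le}}+\partial_t\wt H-\wt{\mathcal LH}.
\end{equation}
Since $\A(\Lambda)/\Lambda$ is nonincreasing, Lemma \ref{size} shows that $H$ has size $\la\A(\Lambda)/\Lambda$.

\begin{lemma}\label{LH}
For $p<\infty$, we have $\|\mathcal LH\|_{L^p(\mu)}\la\A(\Lambda)$.
\end{lemma}
\begin{proof}
Both $\cN^\chi$ and the derivatives of $H$ are Wick ordered. We expand their product according to the number of contractions between them.

\emph{No contraction.} Decouple, and let $A$ be the shell of the factor of $H$ that was differentiated. Decompose the three factors of $\cN^\chi$ dyadically. Let $A'\gtrsim A$ be the largest of their shells, and condition on the other two factors. The result is a Gaussian vector whose covariance is at most $C\sigma_{A'}$ times the squared $L^\infty$ norm of the product of these two. In $L^p$, this bound is $O(A'^{3\delta-1+\eps'})$, which is summable in $A'$. By comparison, this part of $\mathcal LH$ is $\la A^\delta$ times the size of $H$. Since $A^\delta\le\Lambda$, this is acceptable.

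\emph{One contraction.} Two factors of $H$, with frequencies $x$ and $y$, are replaced by a quadratic expression. If they are opposite, it is
\[
2i\chi_x\chi_y(\sigma_y-\sigma_x)\wh V(j),\qquad j=x-y .
\]
Otherwise it is
\[
i\chi_x\chi_y(\sigma_x+\sigma_y)\wh{U^2}(j),\qquad j=x+y .
\]
Fix the shell $P\lesssim M_u$ of $j$. By \eqref{conv}, the Fourier coefficients $\wh V(j)$ and $\wh{U^2}(j)$ are $O(P^{\delta-1/2})$ in $L^2(\mu)$. Let $\mathsf t$ be the new coefficient, obtained by summing over $x$.

For an operator, every flattening of the new polynomial is
\begin{equation}\label{tt}
\lesssim P^{\delta-1/2}\max\Big(\sup_m\|\mathsf t(m,\cdot)\|_{\ell^2},\ \sup_{m'}\|\mathsf t(\cdot,m')\|_{\ell^2}\Big).
\end{equation}
This is immediate when the two new frequencies $n,n'$ are on the same side. When they are on different sides, suppose that $\jb n\le\jb{n'}$, so that $\jb{n'}\gtrsim P$. Then use the Hilbert--Schmidt norm and
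\[
\sum_n\sigma_n\max(\jb n,P)^{\delta-1}\lesssim P^{2\delta-1}.
\]
New frequencies in a shell $A'\gg P$ give $A'^{\delta-1/2}$ in place of $P^{\delta-1/2}$, which absorbs the loss in Lemma \ref{NCK}.

For an opposite pair, and for a non-opposite pair with $\jb x+\jb y\lesssim P$, we have
\[
\sum_x\frac{(\sigma_x\mp\sigma_y)^2}{\sigma_x\sigma_y}\lesssim P .
\]
In the opposite case we have used $|\sigma_x-\sigma_y|\lesssim\sigma_xP/\jb x$ for $\jb x\gg P$. By Cauchy--Schwarz in $x$, and by \eqref{tt} for operators, these terms are $\la P^\delta$ times the size of $H$. This is acceptable.

There remains a non-opposite pair with $\jb x\sim\jb y\gg P$, which occurs only in cubic and wide blocks. Then $|\mathsf t|\la M^{2\delta-1}$. Indeed, if $\jb x\sim M$, this follows from the second part of Lemma \ref{count}(c). If $\jb x\ll M$, then $|\Omega|\sim M^\alpha$. By \eqref{tt}, a wide block contributes $\la M^{3\delta-1}$. By \eqref{conv}, a cubic block contributes $\la(\sigma_{N_4}|E|)^{1/2}M^{3\delta-1}$. Both are $\lesssim\A(1)$.

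\emph{Two contractions.} This occurs only for cubic blocks. The three factors of $H$ are replaced by $\wh U(n_4)$ times
\[
2i\chi_{n_1}\chi_{n_2}\chi_{n_3}\,\sigma_{n_1}\sigma_{n_2}\sigma_{n_3}\big(\sigma_{n_1}^{-1}-\sigma_{n_2}^{-1}+\sigma_{n_3}^{-1}\big).
\]
The last factor equals $\Omega+\sigma_{n_4}^{-1}$. The coefficients of $H$ are $O(1/|\Omega|)$, so by \eqref{cub} the sum over $n_1,n_2,n_3$ is $\la L^{-2\beta}$. The contribution is again $\la\A(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proba}]
By Lemma \ref{gibbs}, bounds in $L^{2p}(\mu)$ imply bounds in $L^p(\rho_\chi)$. By stationarity they hold at every time. The polynomials $G$, $H$ and $\P_Eu$ have time derivatives $O(M^C)$ in $L^p$, by \eqref{conv}. The inequality
\[
\sup_{[0,T]}g^p\le T^{-1}\int_0^Tg^p+p\int_0^Tg^{p-1}|g'|,\qquad g\ge0,
\]
therefore allows us to take their suprema in time, at the cost of $M^{C/p}$. This proves the required bounds for $\P_Eu$, for local blocks, and for $\Lambda\gtrsim M$.

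For $M_u^\delta\le\Lambda\lesssim M$, \eqref{nf} and H\"older's inequality give
\[
[G]_\Lambda\lesssim\Lambda\sup_{[0,T]}\|H\|+\Big(\Lambda\int_0^T\big(\|G^{\le}\|+\|\mathcal LH\|\big)^pdt\Big)^{1/p}.
\]
By Lemmas \ref{size} and \ref{LH}, this is $\la M^{C/p}\A(\Lambda)$ in $L^p(\rho_\chi)$. Smaller values of $\Lambda$ follow by subdividing the interval. There are $O(M^C)$ blocks and admissible sets with largest shell $M$. We conclude by taking $p$ large.
\end{proof}

\section{Global convergence and the flow property}

\subsection{Convergence of the whole sequence}
By time reversal it suffices to work on $[0,T]$. Take $\eps$ as in Proposition \ref{stab}, with $r+\frac\delta2+\eps<0$. For dyadic $N$ put $\K_*=(\log N)^\eta$. We take $\eta>0$ so small that the exponential in Proposition \ref{stab} is at most $N^{\eps/2}$ when $\K\le4\K_*$ and $N$ is large. Let $\eps_1>0$ be small and let $A$ be a large integer. Both are fixed below.

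We claim that, almost surely, the following hold for all large dyadic $N$ and all $N'\in(N,2N]$:
\begin{itemize}
\item[(i)] $\|\Pi_{2N}\phi\|_{L^2}\le N$;
\item[(ii)] $\K_M(0)\le\K_*$ for $M\le N^{\eps_1}$;
\item[(iii)] $\K_M(\vartheta)\le1$ for $M>N^{\eps_1}$ and $\vartheta\in N^{-A}\Z\cap[0,1]$.
\end{itemize}

Property (i) follows from Markov's inequality and the Borel--Cantelli lemma. By Lemma \ref{gibbs}, $f_N$ is almost surely bounded along dyadic $N$, so we may work on an event $\{\sup_Nf_N\le C_0\}$. By the same lemma, $\mu(f_\chi>f_N+1)=O(N^{-p})$ for every $p$. Outside this event we have $d\mu\le C\,d\rho_\chi$.

Proposition \ref{proba} now shows that (ii), which does not depend on $N'$, fails with probability $O((\log N)^{-2})$. It also shows that (iii) fails, for some $N'$ and $\vartheta$, with probability $O(N^{-1})$. These bounds are summable over dyadic $N$, which proves the claim.

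Assume (i)--(iii), with $N$ large. We show that $\K(\vartheta)\le2\K_*$ for all $\vartheta\in[0,1]$. This holds at $\vartheta=0$, and $\K$ is continuous in $\vartheta$. So it suffices to prove the bound at $\vartheta$ under the assumption that $\K\le4\K_*$ on $[0,\vartheta]$. On that interval, Proposition \ref{stab} gives
\begin{equation}\label{der}
\|\partial_\vartheta U\|_{L^2([0,T];H^{-s})}\le N^{-\eps/2}.
\end{equation}

By \eqref{K} with $\Lambda\to\infty$, the functions $\P_{\le M}U$ and $\partial_t\P_{\le M}U$ are $O(\K_*M^C)$ in $L^\infty_tL^2_x$. Interpolating in time with \eqref{der}, we obtain
\begin{equation}\label{low}
\sup_{[0,T]}\|\P_{\le M}(U^\vartheta-U^0)\|_{L^2}\lesssim\K_*M^CN^{-\eps/3}.
\end{equation}
For $M\le N^{\eps_1}$, the quantity $\K_M$ involves only frequencies $O(M)$, where $\chi=1$. It is a Lipschitz function of the corresponding part of the trajectory, with constant $O(\K_*^2M^C)$. If $\eps_1$ is small, (ii) and \eqref{low} give $\K_M(\vartheta)\le2\K_*$.

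Next, differentiate \eqref{path} in $\vartheta$. By (i), conservation of mass and \eqref{der}, we get $\sup_{[0,T]}\|\partial_\vartheta u\|_{L^2}\le N^C$. So every $\K_M$ is $N^C$-Lipschitz on $[0,\vartheta]$. If $A$ is large, (iii) gives $\K_M(\vartheta)\le2$ for $M>N^{\eps_1}$. This closes the continuity argument.

We now take $\vartheta=1$. We use \eqref{low} for frequencies up to $N^{\eps_1}$, and the second bound in \eqref{K} for higher ones. This gives, for some $\kappa>0$,
\[
\sup_{N<N'\le2N}\ \sup_{[0,T]}\|u_{N'}-u_N\|_{H^r}\le N^{-\kappa}
\]
for all large dyadic $N$. The convergence statement of Theorem \ref{main} follows.

\subsection{Invariance, the equation and the group law}
Let $d\rho_N=Z_N^{-1}e^{-f_N}d\mu$. It is invariant under the flow
\[
\Phi_N(t)\phi=u_N(t)+S(t)(1-\Pi_N)\phi .
\]
By Lemma \ref{gibbs}, $\rho_N\to\rho$ in total variation, with densities bounded in $L^2(\mu)$. We have just shown that $\Phi_N(t)\to\Phi(t)$ almost surely. Testing against bounded continuous functions on $H^r$ shows that $\Phi(t)$ preserves $\rho$.

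By \eqref{conv}, $\|\cN_N-\cN_M\|_{L^2(\mu;H^{-1})}\lesssim M^{-\beta}$ for $N\ge M$. By invariance, the differences
\[
\cN_N(u_N)-\cN_M(u_N)\qquad\text{and}\qquad\cN(u)-\cN_M(u)
\]
tend to zero in probability in $L^1([-T,T];H^{-1})$ as $M\to\infty$, uniformly in $N\ge M$. For fixed $M$, the map $\cN_M$ is continuous. Hence $\cN_N(u_N)\to\cN(u)$ in probability in that space, and we can pass to the limit in \eqref{Gal}.

Finally, for bounded continuous $\Psi$ we have
\begin{equation}\label{koop}
\|\Psi\circ\Phi_N(t)-\Psi\circ\Phi(t)\|_{L^1(\rho)}\longrightarrow0 .
\end{equation}
By density, invariance and the convergence $\rho_N\to\rho$, this extends to bounded measurable $\Psi$. Write
\[
\Psi\circ\Phi_N(t+t')=\big(\Psi\circ\Phi_N(t)-\Psi\circ\Phi(t)\big)\circ\Phi_N(t')+\big(\Psi\circ\Phi(t)\big)\circ\Phi_N(t').
\]
The first term tends to zero in $L^1(\rho)$, by \eqref{koop} and the invariance of $\rho_N$. The second tends to $\Psi\circ\Phi(t)\circ\Phi(t')$, by \eqref{koop}. Letting $\Psi$ run through a countable family that separates points gives the group law. This completes the proof of Theorem \ref{main}. \qed

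\end{document}
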